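\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Asymptotic enumeration of block designs\\ of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix integers $k>t\ge1$. We find the number of simple $t$-$(n,k,\lambda)$
designs to within a factor $1+O(1/n)$. The formula covers every admissible
index $\lambda$ except those within a power of $\log n$ of either end of the
possible range.

For $t\ge2$, an asymptotic formula was previously available only when $k$ is
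a large multiple of $t$ and $\lambda$ is a large power of $n$. This excludes
triple systems, for which we obtain a closed form.

We use the multidimensional saddle-point method that McKay and Wormald (1990)
and McKay (2011) applied to dense graphs, together with a way of bounding the
remainder of the integral that preserves its cancellation.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $k>t\ge1$ be fixed integers. Let $\cE$ and $\cB$ be the families of all
$t$-subsets and all $k$-subsets of $[n]=\{1,\ldots,n\}$, whose members we call
\emph{edges} and \emph{blocks}. A \emph{simple $t$-$(n,k,\lambda)$ design} is
a subset of $\cB$ that covers each edge exactly $\lambda$ times, and $\lambda$
is its \emph{index}. Write $Z(n,\lambda)$ for the number of these designs.
The case $(t,k)=(1,2)$ gives labelled regular graphs, and $(t,k)=(2,3)$ gives
triple systems. Double counting shows that $Z(n,\lambda)=0$ unless
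\begin{equation}\label{div}
 \binom{k-i}{t-i}\ \text{ divides }\ \lambda\binom{n-i}{t-i}
 \qquad(0\le i\le t).
\end{equation}

Our formulas involve the following parameters.
\begin{align*}
 N&=\tbinom nt &&\text{(the number of edges)}\\
 r&=\tbinom kt &&\text{(the number of edges in a block)}\\
 D&=\tbinom{n-t}{k-t} &&\text{(the number of blocks on an edge)}\\
 p&=\lambda/D,\quad q=1-p &&\text{(the density and its complement)}\\
 \Lambda&=pqD &&\text{(comparable to $\min\{\lambda,D-\lambda\}$)}
\end{align*}
For $0\le i\le t$ we also put
\[
 g_i=\binom{k-i}{t-i},\qquad m_i=\binom ni-\binom n{i-1},\qquad
 \mu_i=\frac{g_i}{D}\binom{n-t-i}{k-t}.
\]

A useful yardstick comes from the independence heuristic
of~\cite{MW,McKay}. Select each block with probability $p$. Any one design is
obtained with probability $(p^pq^q)^{|\cB|}$, and any one edge is covered
$\lambda$ times with probability $\binom D\lambda p^\lambda q^{D-\lambda}$.
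If the edges behaved independently, the number of designs would be
\[
 \widehat Z(n,\lambda)=(p^pq^q)^{(r-1)|\cB|}\binom D\lambda^{N}.
\]

The case $t=1$ is well understood. McKay and Wormald~\cite{MW} showed that
$Z\sim\sqrt2\,\ee^{1/4}\widehat Z$ for dense regular graphs, and
McKay~\cite{McKay} extended their calculation to graphs avoiding a given set
of edges. See~\cite{LW} for all densities and~\cite{GIMM,KLW} for hypergraphs.

For $t\ge2$ much less is known. The sufficiency of~\eqref{div} for fixed
$\lambda$ and large $n$ is a theorem of Keevash~\cite{Kexist}; see
also~\cite{GKLO}. Matching an entropy bound of the kind found by Linial and
Luria~\cite{LL}, he also determined the leading terms of $\log Z$.

\begin{thm}[\cite{Kcount}]\label{keevash}
If $\lambda\ge1$ is fixed and~\eqref{div} holds, then
$Z(n,\lambda)=\widehat Z(n,\lambda)\exp(o(n^t))$.
\end{thm}

Recent work of Lee~\cite{Lee} concerns the related problem of counting partial
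designs. To our knowledge, the only asymptotic formula for $Z$ itself with
$t\ge2$ is that of Kuperberg, Lovett and Peled.

\begin{thm}[\cite{KLP}]\label{klp}
There is an absolute constant $c_1$ such that, if~\eqref{div} holds and
$\min\{p,q\}\,|\cB|\ge(c_1n/t)^{c_1t}$, then
\[
 Z(n,\lambda)\sim(p^pq^q)^{-|\cB|}(2\pi\Lambda)^{-N/2}
 \prod_{i=0}^t\bigl(g_i/\sqrt{\mu_i}\bigr)^{m_i}.
\]
\end{thm}

The constant $c_1$ is large, and the hypothesis forces $k\ge c_1t$. This
leaves open the asymptotic number of designs with small blocks at any density,
and with any fixed block size at low density. We settle both problems except
when $\lambda$ or $D-\lambda$ is less than a power of $\log n$. In particular,
we do not reach Steiner systems or the range of Theorem~\ref{keevash}.

The answer contains finitely many correction terms, which we now define. Let
$M$ be the $\cE\times\cB$ inclusion matrix, and put
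\[
 A=MM^{\mathsf T}/D,\qquad G=M^{\mathsf T}A^{-1}M.
\]
The eigenvalues of $A$ are the $\mu_i$, with multiplicities $m_i$
(see~\cite{Wilson82,KLP}). Let
\[
 \chi(x)=q\ee^{-\ii px}+p\ee^{\ii qx},\qquad
 \phi(x)=\frac{\log\chi(x)}{pq}=-\frac{x^2}2+\sum_{m\ge3}\phi_mx^m .
\]
Let $(\eta_B)_{B\in\cB}$ be a centred Gaussian vector with covariance $G$, and
let $\xi$ be a standard Gaussian variable. Define $a_j$ and $\sigma_j$ by the
identities of formal power series
\begin{align*}
 \sum_{j\ge1}a_jz^{2j}&=\log\E\exp\biggl(\frac1D\sum_{B\in\cB}\,
   \sum_{m\ge3}\phi_mz^{m-2}\eta_B^m\biggr),\\
 \sum_{j\ge1}\sigma_jz^{2j}&=\log\E\exp\biggl(\,\sum_{m\ge3}
   \phi_mz^{m-2}\xi^m\biggr),
\end{align*}
and put $b_j=a_j-N\sigma_j$. Each entry $G_{BB'}$ is a rational function of
$n$ determined by $|B\cap B'|$. Wick's formula therefore gives $b_j$, by a
finite calculation, as a polynomial in $p$ whose coefficients are rational
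functions of~$n$.

\begin{thm}\label{main}
For fixed $k>t\ge1$ there is a constant $C_0$ with the following property.
If~\eqref{div} holds and
\[
 (\log n)^{C_0}\le\lambda\le D-(\log n)^{C_0},
\]
then, uniformly as $n\to\infty$,
\[
 Z(n,\lambda)=\widehat Z(n,\lambda)\,
 \prod_{i=0}^t\bigl(g_i/\sqrt{\mu_i}\bigr)^{m_i}\,
 \exp\biggl(\,\sum_{j=1}^{rt-1}\frac{b_j}{\Lambda^j}+O(n^{-1})\biggr).
\]
\end{thm}

\begin{proof}
We assemble the pieces proved in Section~\ref{s:proof}.
Equation~\eqref{start} writes $Z$ as an integral in $N$ dimensions. It has
$\prod_ig_i^{m_i}$ equivalent saddle-points, and~\eqref{unfold} reduces it to
an integral concentrated near one of them. The change of variables in
Section~\ref{s:change} has Jacobian $\prod_i\mu_i^{-m_i/2}$.
Lemma~\ref{central} evaluates the resulting integral over a small cube, and
also expands the binomial coefficient in $\widehat Z$. Lemma~\ref{remainder}
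shows that the cube accounts for the whole integral. Together these give the
stated formula, but with the sum running up to $j=\lceil\log n\rceil$.
By~\eqref{tail}, the terms with $j\ge rt$ total $O(n^{-1})$.
\end{proof}

The plan of this proof comes from~\cite{MW,McKay}. One chooses radii that
remove the linear term, identifies the equivalent saddle-points, diagonalizes
the quadratic form and discards the rest of the torus. The last step is the
obstacle for designs. The phase of the integrand typically reduces the
integral by a factor $\exp(-\Theta(N/\Lambda))$, while moving one coordinate
out of the cube costs only $\exp(-O(\Lambda))$. So the remainder cannot be
bounded by the integral of the absolute value. We instead freeze the large
coordinates, keep the cancellation in the others, and compare with the main
term by Lemma~\ref{moments} in the Appendix.

Separating large and small coordinates is a familiar device in statistical
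mechanics, and the induction in Lemma~\ref{moments} is in the style of
Dobrushin~\cite{Dobrushin} and Barvinok~\cite{Barvinok}. Cumulant expansions
of arbitrary length for counting integrals were developed by Isaev, McKay and
Zhang~\cite{IMZ}.

From now on we assume the conditions of Theorem~\ref{main}, with $C_0\ge15$
and $n$ large. The letters $c,C$ denote positive constants that depend only on
$t,k$ and may change from line to line. A quantity is \emph{negligible} if it
is smaller than every fixed power of $1/n$. An example is
$\exp(C\log^2n-c\Lambda^{1/5})$.

\section{Triple systems and other 2-designs}\label{s:two}

When $t=2$, the correction terms can be summed explicitly.

\begin{cor}\label{two}
Let $t=2$ and assume the conditions of Theorem~\ref{main}. The number of
simple triple systems of order $n$ and index $\lambda$ is
\[
 \sqrt{3\cdot2^{n-1}}\;(p^pq^q)^{2\binom n3}\binom{n-2}{\lambda}^{\binom n2}
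 \exp\Bigl(\frac n4-\frac1{12}+O(\Lambda^{-1})\Bigr).
\]
For $k\ge4$,
\begin{align*}
 Z(n,\lambda)=\sqrt{r(k-1)^{n-1}}\;\widehat Z(n,\lambda)
 \exp\biggl(&\frac{(k-2)n}2+\frac{(k-1)(k-2)}4-\frac{(r-1)N}{4D}\\
 &-\frac{(k-2)^2(q-p)^2n}{12\Lambda}+O(\Lambda^{-1}+n^{-1})\biggr).
\end{align*}
\end{cor}

\begin{proof}
Here $\mu_0=r$, $\mu_1=(k-1)\frac{n-k}{n-2}$ and
$\mu_2=\frac{(n-k)(n-k-1)}{(n-2)(n-3)}$. Expanding logarithms gives
\begin{equation}\label{prod2}
 \prod_i\bigl(g_i/\sqrt{\mu_i}\bigr)^{m_i}=\sqrt{r(k-1)^{n-1}}\,
 \exp\Bigl(\frac{(k-2)n}2+\frac{(k-1)(k-2)}4+O(n^{-1})\Bigr).
\end{equation}

Next we find $b_1$. We have $\phi_3=-\ii(q-p)/6$ and $\phi_4=(1-6pq)/24$.
The matrix $G/D$ is the orthogonal projection onto the row space of $M$, so
$G$ has diagonal entries $r$ and row sums $D$. Wick's formula gives
\[
 a_1=-\frac{pq\,rN}4-\frac{(q-p)^2}{12D^2}\sum_{B,B'}G_{BB'}^3,\qquad
 \sigma_1=-\frac{pq}4-\frac{(q-p)^2}{12}.
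\]
Write $G_i$ for $G_{BB'}$ when $|B\cap B'|=i$. It is bounded, and it is a
quadratic polynomial in $i$ because the rows of $G$ lie in the row space
of~$M$. The identity $MG=DM$ says that the average of $G_{BB'}$ over the
blocks $B'\supset e$ is $1$ if $e\subset B$ and $0$ otherwise. Taking
$|e\cap B|=i$, we get
\[
 G_i+\frac{(k-2)(k-i)}n\,(G_{i+1}-G_i)=\mathbf 1_{i=2}+O(n^{-2})
 \qquad(i=0,1,2).
\]
Hence $G_0=O(n^{-2})$, $G_1=O(n^{-1})$, $G_3=3+O(n^{-1})$ and
$G_2=1-2(k-2)^2/n+O(n^{-2})$. It follows that
\[
 \frac1{D^2}\sum_{B,B'}G_{BB'}^3
 =\frac N{rD}\sum_i\binom ki\binom{n-k}{k-i}G_i^3=N+(k-2)^2n+O(1),
\]
and so
\begin{equation}\label{b1}
 \frac{b_1}\Lambda=-\frac{(r-1)N}{4D}-\frac{(k-2)^2(q-p)^2n}{12\Lambda}
 +O(\Lambda^{-1}).
\end{equation}
Lemma~\ref{higher} below evaluates the terms with $j\ge2$. Adding them
to~\eqref{prod2} and~\eqref{b1} gives the result. For $k=3$ we use
$N/D=(n+1)/2+O(n^{-1})$, and the two terms in $n/\Lambda$ cancel.
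\end{proof}

The formula appears accurate well outside the range in which we have proved
it. For $n=19$ and $\lambda=1$ it gives $1.22\times10^{27}$, and the true
number of labelled Steiner triple systems is about
$1.35\times10^{27}$~\cite{KO}.

\section{Proof of Theorem~\ref{main}}\label{s:proof}

The number $Z(n,\lambda)$ is the coefficient of $\prod_ez_e^\lambda$ in
$\prod_B(1+\prod_{e\subset B}z_e)$. We extract it by integrating over the
circles $z_e=(p/q)^{1/r}\ee^{\ii\theta_e}$. For any vector
$\theta\in\R^\cE$, write $\theta_B=\sum_{e\subset B}\theta_e$. Then
\begin{equation}\label{start}
 Z(n,\lambda)=\frac{(p^pq^q)^{-|\cB|}}{(2\pi)^N}
 \int_{[-\pi,\pi]^\cE}F(\theta)\,d\theta,
\end{equation}
where
\[
 F(\theta)=\prod_B\chi(\theta_B)
 =\ee^{-\ii\lambda\sum_e\theta_e}\prod_B(q+p\ee^{\ii\theta_B}).
\]

Let $|x|_*$ be the distance from $x$ to $2\pi\Z$, and let $|\cdot|$ denote the
Euclidean length of a vector. For real $x$ and $m\ge1$,
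\begin{equation}\label{chi}
 |\chi(x)|\le\exp\bigl(-\tfrac15pq\,|x|_*^2\bigr),\qquad
 |\chi^{(m)}(x)|\le2pq.
\end{equation}
The first bound follows from $|\chi(x)|^2=1-2pq(1-\cos x)$. On the complex
unit disc $|\chi-1|\le(\ee-2)pq$, so $|\phi|\le1$ there, and hence
$|\phi_m|\le1$ for all $m$.

\subsection{Locating the saddle-points}\label{s:lattice}

The modulus of $F$ is greatest on
\[
 \Gamma=\{\gamma\in\R^\cE:\gamma_B\in2\pi\Z\text{ for all }B\in\cB\}.
\]
Put $J=\prod_ig_i^{m_i}$ and $h=2\pi/\prod_ig_i$. Part (a) of the next lemma
is essentially Wilson's diagonal form~\cite{Wilson90}. The averaging in part
(b) is the cone argument known from coboundary expansion~\cite{LM}.

\begin{lemma}\label{lattice}
\textup{(a)} We have $2\pi\Z^\cE\subseteq\Gamma\subseteq h\Z^\cE$, the first
inclusion has index $J$, and $F$ is $\Gamma$-periodic.

\textup{(b)} For every $\theta\in\R^\cE$,
$\ \dist(\theta,\Gamma)^2\le CD^{-1}\sum_B|\theta_B|_*^2$.
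\end{lemma}

\begin{proof}
Call $\{s_1<\dots<s_i\}\subseteq[n]$ \emph{standard} if $s_a\ge2a$ for all
$a$. There are $m_i$ standard sets of size $i\le t$. We use a theorem of
Bier~\cite{Bier}: for $j\le n/2$, the inclusion matrix of the standard sets of
size at most $j$ against all $j$-sets is square and has determinant $\pm1$.

Taking $j=t$, we can write uniquely $\theta_e=\sum_{S\subseteq e}\beta_S$,
where $S$ runs over standard sets of size at most $t$. Moreover
$\theta\in2\pi\Z^\cE$ if and only if every $\beta_S\in2\pi\Z$. Now
\[
 \theta_B=\sum_{S\subseteq B}g_{|S|}\beta_S .
\]
Taking $j=k$, we see that each $g_{|S|}\beta_S$ is an integer combination of
the $\theta_B$. So $\theta\in\Gamma$ if and only if every
$g_{|S|}\beta_S\in2\pi\Z$. This gives the inclusions and the index.
Periodicity follows from~\eqref{div}, since
$\sum_e\theta_e=\sum_S\binom{n-|S|}{t-|S|}\beta_S$.

For (b), obtain $\gamma\in\Gamma$ by rounding each $\beta_S$ to a nearest
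multiple of $2\pi/g_{|S|}$. Let $Y=[2k]$ and $e\in\cE$. A subset of $Y\cup e$
of size at most $k$ is standard in the ordered set $Y\cup e$ exactly when it
is standard in $[n]$. Apply the previous paragraph to $Y\cup e$, which has
bounded size. For standard $S\subseteq e$, it shows that $g_{|S|}\beta_S$ is a
combination of the $\theta_B$ with $B\subseteq Y\cup e$, with bounded integer
coefficients. Therefore
\[
 \dist(\theta,\Gamma)^2\le\sum_e(\theta_e-\gamma_e)^2
 \le C\sum_e\sum_{B\subseteq Y\cup e}|\theta_B|_*^2.
\]
Average this inequality over all relabellings of $[n]$. The last sum has
$O(N)$ terms, and $N/|\cB|=r/D$, so (b) follows.
\end{proof}

We isolate one saddle-point by an analytic partition of unity. Let $\cP$
consist of one shortest vector from each coset of $\Gamma$ in $h\Z^\cE$, so
that $0\in\cP$. Define
\[
 \omega(x)=\sqrt{\frac\Lambda{2\pi}}\int_{-h/2}^{h/2}
 \ee^{-\Lambda(x-\tau)^2/2}\,d\tau,\qquad
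 \Omega(\theta)=\sum_{\nu\in\cP}\prod_e\omega(\theta_e-\nu_e).
\]
The translates of $\omega$ by $h\Z$ sum to $1$, so
$\sum_{\gamma\in\Gamma}\Omega(\theta+\gamma)=1$. By Lemma~\ref{lattice}(a),
\begin{equation}\label{unfold}
 \int_{[-\pi,\pi]^\cE}F(\theta)\,d\theta
 =J\int_{\R^\cE}F(\theta)\Omega(\theta)\,d\theta.
\end{equation}

\subsection{Change of variables}\label{s:change}

Put $T=A^{-1/2}$ and $\theta=Ty$. Then $\theta_B=(Ly)_B$, where
$L=M^{\mathsf T}T$, and
\[
 L^{\mathsf T}L=DI,\qquad LL^{\mathsf T}=G,\qquad
 \det T=\prod_i\mu_i^{-m_i/2}.
\]
The eigenvalues $\mu_0,\ldots,\mu_t$ tend to the distinct positive limits
$g_0,\ldots,g_t$. Hence $|Ty|$ and $|y|$ are comparable. Also, by Lagrange
interpolation, $T$ is a polynomial in $A$ of degree at most $t$ with bounded
coefficients. Since $A$ is symmetric and non-negative with row sums $r$, we
obtain
\begin{equation}\label{norms}
 \sum_{e'}|T_{ee'}|\le C,\qquad\sum_e|L_{Be}|\le C,\qquad
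 \sum_B|L_{Be}|\le CD.
\end{equation}

Set $\delta=\Lambda^{-2/5}$. For a power series $H=\sum_\alpha H_\alpha
y^\alpha$ in the variables $y_e$, define
\[
 \|H\|=\sum_\alpha|H_\alpha|(2\delta)^{|\alpha|}.
\]
This norm is submultiplicative. By~\eqref{norms}, the linear forms $(Ty)_e$
and $(Ly)_B$ all have norm at most some $\eps=O(\delta)$.

\subsection{Estimating the main part of the integral}\label{s:central}

Put $j_0=\lceil\log n\rceil$ and
$I_0=\int_{[-\delta,\delta]^\cE}F(Ty)\,dy$.

\begin{lemma}\label{central}
With negligible relative errors,
\begin{align*}
 I_0&=(2\pi/\Lambda)^{N/2}\exp\Bigl(\,\sum_{j\le j_0}a_j\Lambda^{-j}\Bigr),\\
 \binom D\lambda p^\lambda q^{D-\lambda}
 &=(2\pi\Lambda)^{-1/2}\exp\Bigl(\,\sum_{j\le j_0}\sigma_j\Lambda^{-j}\Bigr).
\end{align*}
Furthermore, let $X\subseteq\cE$, set $y_e=0$ for $e\in X$, and let $H$ be a
power series in the other variables. Then
\begin{equation}\label{compare}
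 \biggl|\int_{[-\delta,\delta]^{\cE\setminus X}}H(y)F(Ty)\,dy\biggr|
 \le(2\sqrt\Lambda\,)^{|X|}\,\|H\|\,|I_0|.
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
 f_z(y)=\frac1D\sum_B\sum_{m\ge3}\phi_mz^{m-2}
 \bigl(\sqrt\Lambda\,(Ly)_B\bigr)^m .
\]
On the cube, $F(Ty)=\exp(-\Lambda|y|^2/2+f_z(y))$ with $z=\Lambda^{-1/2}$.
Let the $y_e$ be independent with density $\zeta^{-1}\ee^{-\Lambda y^2/2}$ on
$[-\delta,\delta]$. The normalizing constant $\zeta$ is $\sqrt{2\pi/\Lambda}$
up to a negligible relative error.

Let $|z|\le z_0=c\Lambda^{-3/10}$. By~\eqref{norms}, the terms of $f_z$ that
involve a given variable $y_e$ have total norm at most
\[
 C\sum_{m\ge3}m|z|^{m-2}(C\sqrt\Lambda\,\delta)^m
 \le C|z|\Lambda^{3/10}\le\tfrac14,
\]
provided $c$ is small. So Lemma~\ref{moments} applies to $f_z$. At
$z=\Lambda^{-1/2}$, its two parts give~\eqref{compare}, because
$3/(2\zeta)\le2\sqrt\Lambda$.

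Lemma~\ref{moments}(a) also writes $\E\,\ee^{f_z}$ as a product of $N$
factors, each analytic in $z$ and within $\frac13$ of~$1$. Hence
$\log\E\,\ee^{f_z}$ is analytic and bounded by $N$ for $|z|\le z_0$. It is
even in $z$, since $f_{-z}(y)=f_z(-y)$. By Cauchy's estimate, the terms of its
Taylor series beyond $z^{2j_0}$ contribute $O(N(C\Lambda^{-1/5})^{2j_0})$ at
$z=\Lambda^{-1/2}$. This is negligible.

For $j\le j_0$, the coefficient of $z^{2j}$ is a polynomial in the moments of
$\sqrt\Lambda\,y_e$. Each term has total order at most $6j$, and the
coefficients have absolute sum at most $(CNj)^{Cj}$. With standard Gaussian
moments this polynomial equals $a_j$, since $LL^{\mathsf T}=G$. Truncating the
Gaussians at $\sqrt\Lambda\,\delta=\Lambda^{1/10}$ changes each product of
moments by at most $(Cj)^{Cj}\exp(-\Lambda^{1/5}/4)$. The total change is
negligible, which proves the formula for $I_0$.

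Finally, $\binom D\lambda p^\lambda q^{D-\lambda}
=\frac1{2\pi}\int_{-\pi}^\pi\chi(y)^D\,dy$. The range $|y|>\delta$ is
negligible by~\eqref{chi}, and the argument above in one variable deals with
the rest.
\end{proof}

\subsection{Bounding the remainder of the integral}\label{s:remainder}

\begin{lemma}\label{remainder}
With negligible relative error,
$\int_{\R^\cE}F(Ty)\Omega(Ty)\,dy=I_0$.
\end{lemma}

\begin{proof}
Divide $\R^\cE$ according to the set $X$ of coordinates that exceed $\delta$
in absolute value. Write a point as $w+y$, where $w$ is supported on $X$ and
$y\in[-\delta,\delta]^{\cE\setminus X}$. Put $u=Tw$ and
\[
 H_w(y)=\frac{F(u+Ty)}{F(Ty)}\,\Omega(u+Ty).
\]
We will prove that
\begin{equation}\label{goal}
 \|H_0-1\|\le CN\ee^{-c\Lambda},\qquad
 \|H_w\|\le C\ee^{-c\Lambda|w|^2}.
\end{equation}
Granting this, apply~\eqref{compare} for each fixed $w$. The region
$X=\emptyset$ contributes $I_0(1+O(N\ee^{-c\Lambda}))$. The other regions
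contribute at most
\[
 C|I_0|\sum_{X\ne\emptyset}\biggl(2\sqrt\Lambda
 \int_{|x|>\delta}\ee^{-c\Lambda x^2}dx\biggr)^{|X|}
 \le C|I_0|\Bigl(\bigl(1+C\ee^{-c\Lambda^{1/5}}\bigr)^N-1\Bigr),
\]
which is a negligible multiple of $|I_0|$. It remains to prove~\eqref{goal}.

\medskip\noindent\emph{The ratio of integrands.}
Put $\ell_B=(Ly)_B$. As $w$ and $y$ have disjoint supports,
$\sum_Bu_B\ell_B=D\,w\cdot y=0$. Therefore
\[
 \frac{F(u+Ty)}{F(Ty)}=\prod_BR_B,\qquad
 R_B=\frac{\chi(u_B+\ell_B)}{\chi(\ell_B)}\,\ee^{pq\,u_B\ell_B}.
\]
If $|u_B|\le\frac14$, the mixed quadratic term cancels and
\[
 R_B=\chi(u_B)\exp\Bigl(pq\sum_{m\ge3}\phi_m
 \bigl((u_B+\ell_B)^m-u_B^m-\ell_B^m\bigr)\Bigr).
\]
The exponent has norm at most $Cpq(\delta u_B^2+\delta^2|u_B|)$. If
$|u_B|>\frac14$, then~\eqref{chi} gives
\[
 \|R_B\|\le\bigl(|\chi(u_B)|+Cpq\,\delta\bigr)
 \exp\bigl(Cpq\,\delta|u_B|\bigr).
\]
The bound on $|\chi|$ in~\eqref{chi} is itself bounded away from zero. So in
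both cases
\[
 \|R_B\|\le\exp\bigl(-\tfrac15pq\,|u_B|_*^2
 +Cpq(\delta u_B^2+\delta^2|u_B|)\bigr).
\]
Now $\sum_Bu_B^2=D|w|^2$. Since every non-zero entry of $w$ exceeds $\delta$
in absolute value,~\eqref{norms} gives $\sum_B|u_B|\le CD|w|^2/\delta$.
Lemma~\ref{lattice}(b) then yields
\begin{equation}\label{ratio}
 \biggl\|\frac{F(u+Ty)}{F(Ty)}\biggr\|
 \le\exp\bigl(-c\Lambda\dist(u,\Gamma)^2+C\delta\Lambda|w|^2\bigr).
\end{equation}

\medskip\noindent\emph{The partition of unity.}
Let $x$ be real, let $\ell$ be a linear form with $\|\ell\|\le\eps$, and put
$\rho(x)=\max\{0,|x|-h/2\}$. We have
\[
 \bigl\|\ee^{-\Lambda(x+\ell)^2/2}\bigr\|
 \le\ee^{-\Lambda x^2/2+\Lambda|x|\eps+\Lambda\eps^2/2}
 \le\ee^{-\Lambda x^2/4+3\Lambda\eps^2/2}.
\]
Integrating this over the interval in the definition of $\omega$, and over its
complement, gives
\begin{align*}
 \|\omega(x+\ell)\|&\le2\exp\bigl(C\Lambda\delta^2-\Lambda\rho(x)^2/4\bigr),\\
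 \|\omega(x+\ell)-1\|&\le\ee^{-c\Lambda}\qquad\text{if }|x|\le h/4.
\end{align*}
These imply the first part of~\eqref{goal}, on summing over $\nu$ one
coordinate at a time. They also imply that, for all $\nu_e\in h\Z$,
\begin{equation}\label{window}
 \bigl\|\omega\bigl(u_e-\nu_e+(Ty)_e\bigr)\bigr\|\le(1+\ee^{-c\Lambda})
 \exp\bigl(C\Lambda\delta^2u_e^2-\Lambda\rho(u_e-\nu_e)^2/8\bigr).
\end{equation}
Indeed, if $|u_e|>h/4$, the first term of the exponent absorbs the loss. If
$|u_e|\le h/4$, then either $\nu_e=0$ or $\rho(u_e-\nu_e)\ge h/4$.

\medskip\noindent\emph{Combining the bounds.}
Let $\Delta_\nu^2=\sum_e\rho(u_e-\nu_e)^2$, so that $\Delta_\nu$ is the
distance from $u$ to the cube $\nu+[-h/2,h/2]^\cE$. Suppose $\nu\in\cP$. Let
$u'$ be the point of this cube nearest to $u$, and let $\gamma$ be a point of
$\Gamma$ nearest to $u'$. As $\gamma\in h\Z^\cE$, we have
$|u'-\nu|\le|u'-\gamma|$. As $\nu$ is shortest in its coset,
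$|\nu|\le|\nu-\gamma|\le2|u'-\gamma|$. Hence $|u'|\le3\dist(u',\Gamma)$, and
\[
 |u|\le3\dist(u,\Gamma)+4\Delta_\nu .
\]
Together with~\eqref{ratio} and~\eqref{window}, this gives
\[
 \|H_w\|\le2\exp\bigl(-c\Lambda|u|^2+C\delta\Lambda|w|^2\bigr)
 \sum_{\nu\in h\Z^\cE}\ee^{-\Lambda\Delta_\nu^2/16}.
\]
The last sum is a product over $e$. Each factor is at most $3$, and is at most
$1+\ee^{-c\Lambda}$ when $|u_e|\le h/4$. So the sum is at most
$2\exp(C|u|^2)$. Since $|u|$ and $|w|$ are comparable, $\delta\to0$ and
$\Lambda\to\infty$, the second part of~\eqref{goal} follows.
\end{proof}

\subsection{The size of the correction terms}\label{s:size}

We now show that only boundedly many of the $b_j$ matter. Call a pair $(d,i)$
of non-negative integers \emph{$j$-admissible} if $r(d+i)>j$, except that
$(1,0)$ is excluded when $j\ge t$.

\begin{lemma}\label{size}
For all $j\ge1$,
\[
 |b_j|\le(2j)^{Cj}\max\bigl\{n^{t-d}(pq)^i:
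 (d,i)\text{ is $j$-admissible}\bigr\}.
\]
\end{lemma}

\begin{proof}
The coefficient $b_j$ depends only on $n$ and $p$. We hold these fixed and
replace $1/\Lambda$ by a free parameter $x\to0^+$. Interpolate between
independent edges and the true integrand by
\[
 \Phi_s(\theta)=\sum_e\phi(\theta_e)+\frac sD\sum_BU_B,\qquad
 U_B=\phi(\theta_B)-\sum_{e\subset B}\phi(\theta_e).
\]
The Hessian of $-\Phi_s$ at the origin is $A_s=I+s(A-I)$. For integrals over a
small fixed cube, Laplace's method gives an asymptotic series
\begin{equation}\label{laplace}
 \log\frac{\int\ee^{\Phi_s/x}\,d\theta}{\int\ee^{\Phi_0/x}\,d\theta}
 \sim-\tfrac12\log\det A_s+\sum_{j\ge1}b_j(s)x^j,
\end{equation}
with $b_j(0)=0$ and $b_j(1)=b_j$. It holds for $0\le s\le1$, and uniformly for
complex $s$ near~$0$.

\medskip\noindent\emph{Reduction to Taylor coefficients.}
By Wick's formula, $b_j(s)+N\sigma_j$ is a sum over graphs with at most $2j$
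vertices and at most $3j$ lines. Each vertex contributes a factor linear in
$s$, and each line contributes an entry of $A_s^{-1}$. Put
$Q(s)=\prod_{i=0}^t(1+s(\mu_i-1))$. The entries of $Q(s)A_s^{-1}$ are
polynomials of degree at most $t$. So $Q(s)^{3j}b_j(s)$ is a polynomial of
degree at most $Cj$. The coefficients of $Q$ are bounded, and $Q(1)\ge c$.
Hence, for any polynomial $P$ of degree at most $2$,
\begin{equation}\label{transfer}
 |b_j-P(1)|\le C^j\sum_{\ell\le Cj}\bigl|[s^\ell]\,(b_j(s)-P(s))\bigr|.
\end{equation}

Let $\E_0$ denote normalized integration against $\ee^{\Phi_0/x}$, with values
regarded as series in $x$. Under $\E_0$ the coordinates are independent. Let
$\kappa$ denote the corresponding joint cumulant.
Differentiating~\eqref{laplace} at $s=0$ gives
\begin{equation}\label{cumulant}
 [s^\ell]\,b_j(s)=[x^j]\,\frac1{\ell!\,D^\ell}
 \sum_{B_1,\ldots,B_\ell}\kappa(U_{B_1}/x,\ldots,U_{B_\ell}/x).
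\end{equation}

\medskip\noindent\emph{Centred variables.}
We use the variables of the loop series~\cite{CC}, namely
\[
 v_e=\frac{\ee^{\ii\theta_e}-1}{q+p\ee^{\ii\theta_e}}.
\]
They satisfy $1-pv_e=1/(q+p\ee^{\ii\theta_e})$ and
$1+qv_e=\ee^{\ii\theta_e}/(q+p\ee^{\ii\theta_e})$. Consequently
\[
 \ee^{pqU_B}=q\prod_{e\subset B}(1-pv_e)+p\prod_{e\subset B}(1+qv_e)
 =1+pqW_B,
\]
where
\[
 W_B=\sum_{S}\bigl(q^{|S|-1}-(-p)^{|S|-1}\bigr)\prod_{e\in S}v_e
\]
and $S$ runs over the sets of at least two edges of $B$. Thus
\begin{equation}\label{U}
 U_B=\sum_{u\ge1}\frac{(-pq)^{u-1}}u\,W_B^u .
\end{equation}

Put $V_m=\E_0v_e^m$. We have $\phi'(\theta_e)=\ii v_e$ and
$dv_e/d\theta_e=\ii(1-pv_e)(1+qv_e)$. Integration by parts therefore gives
$V_0=1$, $V_1=0$ and
\begin{equation}\label{rec}
 V_{m+1}=-\frac{mx}{1-m\,pq\,x}\bigl(V_{m-1}+(q-p)V_m\bigr).
\end{equation}
By induction, for $m\ge1$ the series $V_m$ is a sum of multiples of
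$x^a(pq\,x)^i$ with $m/2\le a\le m-1$. For each $i$, the multipliers have
absolute sum at most $(2m)^{C(m+i)}$.

\medskip\noindent\emph{Counting powers.}
Expand~\eqref{cumulant} by multilinearity. For each $a\le\ell$, choose an
exponent $u_a$ in~\eqref{U} and a monomial of $W_{B_a}^{u_a}$. Let that
monomial have degree $k_a$ and support $S_a\subseteq\cE$. Then
\[
 2u_a\le k_a\le|S_a|+r(u_a-1).
\]
Only choices with $\sum_ak_a\le2(j+\ell)$ affect the coefficient of $x^j$.

The cumulant vanishes unless the supports are connected. In that case we may
order them so that each $S_a$ with $a\ge2$ meets an earlier one. Then $B_a$
has $t+d_a$ points in $B_1\cup\dots\cup B_{a-1}$, for some
$0\le d_a\le k-t$. Put $d=\sum_{a\ge2}d_a$. The blocks cover
$k+(\ell-1)(k-t)-d$ points, so $d$ does not depend on the order. For given
$d$, the number of sequences of blocks is at most
$(2\ell)^{C\ell}D^\ell n^{t-d}$.

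Now write the cumulant as a sum of products of moments $V_m$. Each product
contains at least one moment for every edge of $\bigcup_aS_a$. Consider a term
in which the moments supply $i'$ factors $pq\,x$. Its total power of $pq$ is
$i=i'+\sum_a(u_a-1)$. Its power $j$ of $x$ satisfies
\[
 j\le i'+\sum_ak_a-\Bigl|\bigcup_aS_a\Bigr|-\ell .
\]
At most $\binom{t+d_a}t$ edges of $S_a$ occur in earlier supports. Using the
bound on $k_a$, we conclude that
\[
 j+1\le ri+\sum_{a\ge2}\biggl(\binom{t+d_a}t-1\biggr).
\]
The sum is at most $rd$, and it equals $t$ when $d=1$. Hence $(d,i)$ is
$j$-admissible.

When $\ell\le Cj$, the choices of exponents, monomials, products of moments
and terms of those moments have total weight at most $(2j)^{Cj}$. So the terms
of type $(d,i)$ contribute at most $(2j)^{Cj}n^{t-d}(pq)^i$
to~\eqref{cumulant}, and only $O(j^2)$ types occur. Now
apply~\eqref{transfer} with $P=0$.
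\end{proof}

If $j\ge rt$, every $j$-admissible pair has $d+i\ge t+1$. Since
$npq\le C\Lambda$, this gives $n^{t-d}(pq)^i\le C\Lambda^{t+1}/n$. Choose
$C_0$ so large that $(2j_0)^C\le\Lambda^{1/2}$, where $C$ is the constant of
Lemma~\ref{size}. As $rt\ge t+1$, we obtain
\begin{equation}\label{tail}
 \sum_{j=rt}^{j_0}\frac{|b_j|}{\Lambda^j}
 \le\frac Cn\sum_{j=rt}^{j_0}(2j)^{Cj}\Lambda^{t+1-j}=O(n^{-1}).
\end{equation}
This was the last ingredient of Theorem~\ref{main}.

\subsection{The correction terms for 2-designs}\label{s:higher}

\begin{lemma}\label{higher}
Let $t=2$. The sum $\sum_{j=2}^{2r-1}b_j\Lambda^{-j}$ is $O(\Lambda^{-1})$ if
$k\ge4$. If $k=3$, it equals
\[
 \frac{(q-p)^2N}{6D\Lambda}-\frac{2N}{3D^2}+O(\Lambda^{-1}).
\]
\end{lemma}

\begin{proof}
Let $j\ge2$. Admissible pairs with $d\ge1$ have
$n^{2-d}(pq)^i\le1+npq=O(\Lambda)$. Those with $d=0$ have $i>j/r$. If $k\ge4$,
they satisfy $n^2(pq)^i=O(\Lambda)$. If $k=3$ and $j\ge3$, they satisfy
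$n^2(pq)^i=O(\Lambda^2)$. All these cases contribute $O(\Lambda^{-1})$.

It remains to evaluate the terms of~\eqref{cumulant} with $k=3$, $j=2$ and
$d=0$. Here the blocks are distinct, and their incidence graph with their
edges is a tree. For a block with edges $e,f,g$,
\[
 W_B=v_ev_f+v_ev_g+v_fv_g+(q-p)v_ev_fv_g .
\]
Give $x$ weight $1$ and each $v_e$ weight $\frac12$. By~\eqref{rec}, a
monomial of weight $w$ has expectation $O(x^w)$. The coefficient of $x^w$ is
found by treating the $v_e$ as Gaussian with variance $-x$. Also
$V_2=-x-pq\,x^2+O(x^3)$.

For $\ell=1$ we have $\E_0W_B=0$, $\E_0W_B^2=3V_2^2+(q-p)^2V_2^3$ and
$\E_0W_B^3=-6x^3+O(x^4)$, while higher powers give $O(x^4)$. Since
$|\cB|/D=N/3$, the contribution is
\[
 \frac N3\Bigl(\frac{pq(q-p)^2}2-5(pq)^2\Bigr).
\]

For $\ell\ge2$, at least two of the blocks are \emph{leaves}, meaning that
they share only one edge $e$ with the others. The two unshared variables of a
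leaf can be integrated out inside the cumulant. This replaces $U_B/x$ by
\[
 \text{constant}+pq\,v_e^2+\text{terms of weight at least }\tfrac32,
\]
and the constant has no effect. Every $U_B/x$ has weight at least $0$, with
weight-zero part $(v_ev_f+v_ev_g+v_fv_g)/x$. So a contribution to $x^2$
requires exactly two leaves, which makes the blocks a path, and it involves
only these lowest-weight parts.

If $\ell\ge3$, the unshared variable of the block next to a leaf must be
absent, since $V_1=0$. The variable joining that block to the leaf then has
total degree $3$, so the Gaussian cumulant is zero. If $\ell=2$, there are
$ND(D-1)$ ordered pairs of blocks, each with cumulant $2(pq)^2x^2+O(x^3)$.
They contribute $N(pq)^2+O(npq)$.

Apply~\eqref{transfer} with
$P(s)=N\bigl(\frac16pq(q-p)^2-\frac53(pq)^2\bigr)s+N(pq)^2s^2$. It gives
\[
 b_2=N\bigl(\tfrac16pq(q-p)^2-\tfrac23(pq)^2\bigr)+O(\Lambda).
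\]
The lemma follows on dividing by $\Lambda^2$, since $pq=\Lambda/D$.
\end{proof}

\section*{Appendix: A bound for complex weights}

Let $(y_e)_{e\in\cE}$ be finitely many independent real random variables with
$|y_e|\le\delta$, and let $\|\cdot\|$ be the norm of Section~\ref{s:change}.
For a power series $f$ and a set $V\subseteq\cE$, let $f_V$ be obtained from
$f$ by setting the variables outside $V$ to zero. Put $\Xi_V=\E\,\ee^{f_V}$.

\begin{lemma}\label{moments}
Suppose that $f$ has complex coefficients and $f(0)=0$. Suppose also that, for
each $e$, the terms of $f$ involving $y_e$ have total norm at most $\frac14$.
Then for every $V\subseteq\cE$ we have $\Xi_V\ne0$, and
\begin{enumerate}
\item[\textup{(a)}] $|\Xi_V/\Xi_{V\setminus\{e\}}-1|\le\frac13$ for every
 $e\in V$;
\item[\textup{(b)}] $|\E\,H\ee^{f_V}|\le\|H\|\,|\Xi_V|$ for every power series
 $H$ in the variables indexed by $V$.
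\end{enumerate}
\end{lemma}

\begin{proof}
Use induction on $|V|$; the empty set is trivial. For $e\in V$, put
$V'=V\setminus\{e\}$ and $g=f_V-f_{V'}$. Then $\|g\|\le\frac14$, so
$\|\ee^g-1\|\le\ee^{1/4}-1<\frac13$. Let $\E_e$ denote expectation over $y_e$
alone. It does not increase the norm, and it at least halves the norm of a
series divisible by $y_e$.

Applying (b) for $V'$ to $\E_e(\ee^g-1)$ gives
$|\Xi_V-\Xi_{V'}|\le\frac13|\Xi_{V'}|$. This proves (a), and it shows that
$0<|\Xi_{V'}|\le\frac32|\Xi_V|$.

It is enough to prove (b) when $H$ is a non-constant monomial. Choose $e$ so
that $y_e$ divides $H$. By (b) for $V'$,
\[
 |\E\,H\ee^{f_V}|\le\|\E_e(H\ee^g)\|\,|\Xi_{V'}|
 \le\tfrac12\cdot\tfrac43\|H\|\cdot\tfrac32|\Xi_V|=\|H\|\,|\Xi_V|.\qedhere
\]
\end{proof}

\end{document}
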